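# The 1/d Expansion around Dynamical Mean-Field Theory to All Orders: Attractive and Half-Filled Hubbard Models in a Symmetry-Breaking Field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that dynamical mean-field theory is the first term of a controlled expansion in the inverse lattice dimension. We treat two models on the hypercubic lattice: the half-filled repulsive Hubbard model in a staggered field, and the attractive Hubbard model at any filling in a pairing field. For every nonzero field, the free energy, the ground-state energy and the local Green's function have asymptotic expansions to all orders in $1/d$. The remainder bounds depend neither on the interaction nor on the temperature, and a suitable truncation leaves an error that is a stretched exponential in $d$. The leading term is given by the solution of the mean-field equations, which is shown to be unique. The first correction to the free energy is obtained in closed form from the one- and two-particle functions of the impurity model. In zero field we obtain a power-law error bound for the free energy, valid at all couplings and temperatures. The limitations of the method are discussed at the end.

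**Contents**

I. Introduction
II. The 1/d expansion: an overview
III. Absence of zeros for retarded actions
IV. Solution of the mean-field equations
V. Derivation of the expansion
VI. The first two coefficients
VII. Conclusion
Appendix A. Functions of the hopping matrix
Appendix B. Polynomials bounded at the points 1/d

## I. INTRODUCTION

When the hopping on a $d$-dimensional lattice is scaled as $d^{-1/2}$, each self-energy diagram of the Hubbard model becomes local as $d\to\infty$ (Metzner and Vollhardt, 1989; Müller-Hartmann, 1989). The lattice can then be replaced by an impurity in a self-consistent bath (Georges and Kotliar, 1992; Jarrell, 1992). This is the dynamical mean-field theory (DMFT) reviewed by Georges, Kotliar, Krauth, and Rozenberg (1996), whose central statement is that the replacement is exact at $d=\infty$. That statement leaves open how large the error is at finite $d$, and whether it can be reduced systematically.

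Several schemes for the corrections exist. Schiller and Ingersent (1995) and Georges *et al.* (1996, Sec. IX) introduced self-consistent clusters, which were studied further by Zaránd, Cox, and Schiller (2000). Rubtsov, Katsnelson, and Lichtenstein (2008) expanded around the impurity in dual fermions. The order in $1/d$ of the resulting diagrams is discussed by Otsuki, Hafermann, and Lichtenstein (2014) and by Rohringer *et al.* (2018). These analyses proceed diagram by diagram and do not bound the sum of the omitted terms.

On the mathematical side, Cancès, Kirsch, and Perrin-Roussel (2024) proved the existence of DMFT solutions within iterated perturbation theory. Farhat, Périce, and Petrat (2026) established the mean-field limit of the ground-state energy for lattice bosons. We know of no published bound on the remainder of the $1/d$ expansion for interacting fermions.

Here we prove such a bound at every order, for any interaction strength and temperature. The proof combines three ideas from other contexts.

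* Rayudu, Misawa, Zhao, and Takahashi (2026) proved a Lee-Yang theorem for a class of fermionic Hamiltonians that contains ours. We need a version for retarded actions, which we derive by the method of Lieb and Sokal (1981).
* Absence of zeros makes a Taylor expansion converge far from its base point, a principle developed by Barvinok (2016).
* The terms of a lattice expansion are polynomials in $1/d$, as in the work of Fisher and Gaunt (1964). Chen, Garza-Vargas, Tropp, and van Handel (2024) showed for random matrices how Markov's inequality turns a uniform bound on such functions into a bound on their expansion.

Section II states the results. Sections III and IV establish the Lee-Yang property and solve the mean-field equations. The expansion is derived in Sec. V, and its first two coefficients are identified in Sec. VI.

## II. THE 1/d EXPANSION: AN OVERVIEW

### A. Models

Let $\Lambda=(\mathbb Z/L\mathbb Z)^d$ with $L\ge4$ even. Let $T$ be its adjacency matrix divided by $\sqrt{2d}$, with dispersion $\epsilon_k=\sqrt{2/d}\,\sum_i\cos k_i$. The density of states at $L=\infty$ is denoted by $\rho_d$, and the standard Gaussian density by $\rho$. With $c_x=(c_{x\uparrow},c_{x\downarrow})$ and Pauli matrices $\sigma_i$, we consider

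$$H=\sum_{x,y}T_{xy}\,c_x^\dagger\sigma_1c_y+\sum_xc_x^\dagger b\,c_x+U\sum_x(n_{x\uparrow}-\tfrac12)(n_{x\downarrow}-\tfrac12).\tag{1}$$

Here $b=b_0+\sum_ib_i\sigma_i$ is Hermitian, and we assume

$$U\ge0,\qquad b_3-|b_0|\ge h\quad\text{for some }0<h\le1.\tag{2}$$

The interaction is invariant under on-site unitary rotations of $c_x$. The form (1) therefore covers two standard models with hopping $-T$.

1. *The repulsive model* with staggered field $b_3$, chemical potential $-b_0$ and uniform transverse field $b_1$. One substitutes $c_x\to-\sigma_1c_x$ on odd sites. At half filling, $b_0=0$, any positive staggered field is allowed.
2. *The attractive model* with interaction $-U$, arbitrary chemical potential $b_1$ and pairing field $b_3>0$. One passes to the Nambu spinor $(c_\uparrow,c_\downarrow^\dagger)$, which reverses the sign of the interaction, and rotates $(\sigma_1,\sigma_3)$ into $(\sigma_3,-\sigma_1)$.

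It is convenient to put

$$\bar c=c^\dagger\sigma_3,\qquad a=\sigma_3\sigma_1,\qquad M_0=\sigma_3b,\qquad B(i\omega)=-i\omega\sigma_3+M_0,$$

where $\omega$ runs over the fermionic Matsubara frequencies. Writing $\operatorname{Re}X=(X+X^\dagger)/2$, we have $\operatorname{Re}a=0$ and $\operatorname{Re}B=b_3+b_0\sigma_3\ge h$.

Green's functions are defined by $G(\tau)=\langle T_\tau c(\tau)\bar c(0)\rangle=\beta^{-1}\sum_\omega e^{-i\omega\tau}G(i\omega)$. The free lattice propagator is then $(B+\epsilon_ka)^{-1}$. The conventional Green's function, self-energy and hybridization are $-G\sigma_3$, $\sigma_3\Sigma$ and $\sigma_3\Delta$.

We denote by $f_d$ the free energy per site and by $G_d^{\rm loc}(\tau)$ the on-site Green's function, both at $L=\infty$. The existence of these limits is part of the proof.

### B. Dynamical mean-field equations

The impurity model with hybridization $\Delta(i\omega)$ has the action

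$$S_{\rm imp}=\int\bar c\,(B+\Delta)\,c-U\int_0^\beta\bar c_\uparrow c_\uparrow\bar c_\downarrow c_\downarrow\,d\tau .$$

The sign of the last term comes from the $\sigma_3$ in $\bar c$. If $G$ is the Green's function of this model, the mean-field equations are

$$\Sigma=G^{-1}-B-\Delta,\qquad G_\epsilon=(B+\Sigma+\epsilon a)^{-1},\qquad G=\int\rho(\epsilon)\,G_\epsilon\,d\epsilon.\tag{3}$$

Let $Z_{\rm imp}$ be the impurity partition function divided by that of the bath. We also need the connected two-particle function

$$\kappa(1,2;3,4)=\langle c_1c_2\bar c_4\bar c_3\rangle_{\rm imp}-G_{13}G_{24}+G_{14}G_{23},$$

where each numeral stands for a time and a spin. We regard $\kappa$ as an integral operator on two-particle functions.

### C. Results

Condition (2) is assumed in the three theorems. The letter $C$ denotes absolute constants. The letter $K$ denotes constants that may depend on fixed parameters but not on $d$.

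**Theorem 1.** *For $0<\beta<\infty$, Eqs. (3) have exactly one bounded solution $\Delta$ with $\inf_\omega\operatorname{Re}(M_0+\Delta)>0$. It is the limit of the DMFT iteration started from the isolated atom, and $\Delta(i\omega)=O(1/|\omega|)$.*

**Theorem 2.** *Let $\mathcal O_d$ be $f_d$, or a matrix element of $G_d^{\rm loc}(\tau)$ with $0<\tau<\beta$. There are coefficients $\mathcal O^{(i)}$, independent of $d$, such that for all integers $d,p\ge1$*

$$\Big|\mathcal O_d-\sum_{i=0}^{p-1}\frac{\mathcal O^{(i)}}{d^{\,i}}\Big|\le\left[\frac{C\,\big(p+\ln(1/h)\big)^{20}}{h^{16}\,d}\right]^p.\tag{4}$$

*The same holds for the ground-state energy per site, with coefficients $\lim_{\beta\to\infty}f^{(i)}$.*

Neither $U$ nor $\beta$ appears on the right of (4). For large $d$ we may choose $p$ to be a small multiple of $(h^{16}d)^{1/20}$. The error is then at most $\exp(-h^{4/5}d^{1/20}/C)$.

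**Theorem 3.** *The leading coefficient of $G_d^{\rm loc}$ is the impurity Green's function $G$ of Theorem 1. With $\tilde t=G^{-1}a\Delta$, the first two coefficients of the free energy are*

$$-\beta f^{(0)}=\ln Z_{\rm imp}+\sum_\omega\int\rho\;\operatorname{tr}\big[\ln G-\ln G_\epsilon\big],\tag{5}$$

$$-\beta f^{(1)}=\frac38\sum_\omega\int\rho\;\operatorname{tr}(aG_\epsilon)^4+\frac1{16}\operatorname{Tr}\big[\kappa\,(\tilde t\otimes\tilde t)\big]^2.\tag{6}$$

Equation (5) is the DMFT free energy. The first term of (6) reflects the deviation of $\rho_d$ from a Gaussian. The second describes two neighboring impurities joined by four fermion lines. It is the second-order dual-fermion diagram, and the theorem shows that nothing else contributes at this order.

Thus DMFT has error $O(1/d)$, and adding (6) reduces the error in the free energy to $O(1/d^2)$. The order $1/d$ cannot be improved in general, since $f^{(1)}<0$ already at $U=0$ (Sec. VI.C).

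**Corollary.** *Let $b_0=b_3=0$, and let $f^{(0)}$ be the limit of the DMFT free energy as $b_3\downarrow0$. For all $U\ge0$, $0<\beta\le\infty$ and $d\ge1$,*

$$|f_d-f^{(0)}|\le C\,d^{-1/18}.$$

Indeed, $f_d$ is 1-Lipschitz in $b_3$, and hence so is $f^{(0)}$. Taking $b_3=h$ and $p=1$ in (4) bounds the difference by $2h+C\ln^{20}(e/h)/(h^{16}d)$. The choice $h=d^{-1/18}$ gives the result. The bound holds on both sides of any ordering transition and at the transition itself.

## III. ABSENCE OF ZEROS FOR RETARDED ACTIONS

### A. General formalism

Take any finite set of sites. Let $M$ be a bounded operator on square-integrable functions of site, spin and $\tau\in[0,\beta)$. It may be nonlocal in time. We call $M$ *admissible* if $\operatorname{Re}M$ is bounded below by a positive constant. Admissible operators form an open convex set.

With antiperiodic boundary conditions, $\sigma_3\partial_\tau$ is anti-self-adjoint. Hence $A=\sigma_3\partial_\tau+M$ is invertible for admissible $M$. The ratio of the interacting to the free partition function is

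$$z(M)=\sum_{n\ge0}\frac{U^n}{n!}\sum_{x_1,\dots,x_n}\int d^n\tau\;\det\big[A^{-1}(x_i\tau_is,\,x_j\tau_js')\big]_{2n\times2n}.\tag{7}$$

To define the kernel, write

$$A^{-1}=g+g\,(MA^{-1}M-M)\,g,\qquad g=\tfrac12\sigma_3\operatorname{sgn}(\tau-\tau').$$

The convention $\operatorname{sgn}0=0$ corresponds to the factors $n-\frac12$ in (1). The second term has a continuous kernel of Gram form.

Up to a sign, the minors of $g$ are time-ordered expectations of products of fermion operators, so their modulus is at most 1. Expanding the determinant of a sum and using Gram's inequality, we find that every $n\times n$ minor of $A^{-1}$ is bounded by $K^n$, locally uniformly in $M$. General bounds of this type are given by de Siqueira Pedra and Salmhofer (2008).

It follows that (7) converges for all $U$ and is holomorphic in $M$. The same is true of the series with external fields inserted. Wherever $z\ne0$, the correlation functions are therefore bounded kernels that depend holomorphically on $M$. For static $M$, the partition function of the corresponding Hamiltonian, Hermitian or not, is $\det(1+e^{-\beta\sigma_3M})\,z(M)$. The determinant is nonzero because $A$ is invertible.

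### B. The Lee-Yang property

**Lemma 1.** *If $U\ge0$ and $M$ is admissible, then $z(M)\ne0$, and the interacting Green's function satisfies*

$$\operatorname{Re}G\ge G^\dagger(\operatorname{Re}M)\,G.\tag{8}$$

*Proof.* Restrict the kernel of $A^{-1}$ to a time grid of spacing $\delta$, add $\delta$ times the unit matrix, and call the result $W$. The kernel $g$ is anti-Hermitian, so $\operatorname{Re}A^{-1}$ is a positive operator with a continuous kernel. Hence $\operatorname{Re}W>0$. The polynomial

$$P(y)=\det(1+\operatorname{diag}(y)W)=\det W\,\det(W^{-1}+\operatorname{diag}y)$$

has degree at most one in each variable. It has no zero when all $\operatorname{Re}y_i\ge0$.

Both properties are preserved by $1+u\,\partial_1\partial_2$ for $u\ge0$. To see this, fix $y$ with all $\operatorname{Re}y_i\ge0$ and consider the polynomial $s\mapsto P(y_1+s,y_2+s,y_3,\dots)$. If its degree is below two, then $\partial_1\partial_2P=0$ at $y$. Otherwise $\partial_1\partial_2P/P=1/(s_1s_2)$, where the roots $s_1,s_2$ lie in the open left half plane. Such a product is never negative real, so $P+u\,\partial_1\partial_2P\ne0$.

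Now apply $1+U\delta\,\partial_{x\tau\uparrow}\partial_{x\tau\downarrow}$ at every site and grid time, and set $y=0$. The result is nonzero, and it is a Riemann sum for (7). By the determinant bound it converges to $z(M)$ as $\delta\to0$, with locally uniform bounds.

Consider the admissible part of the complex line through $M$ and the unit operator. At the unit operator $z>0$, since the Hamiltonian is Hermitian. Hurwitz's theorem then gives $z(M)\ne0$.

For (8) we use a rank-one perturbation $v=|u\rangle\langle w|$. Since $e^{-\bar cvc}=1-\bar cvc$,

$$\det(1+A^{-1}v)\,z(M+v)=z(M)\,\big(1+\langle w,Gu\rangle\big).$$

The last factor is therefore nonzero whenever $M+v$ is admissible.

Put $R=(\operatorname{Re}M)^{1/2}$ and $\hat G=RGR$. Suppose there are unit vectors $u,w$ for which $s=\langle w,(2\hat G-1)u\rangle$ has $|s|>1$. Let $\alpha=\langle w,u\rangle$ and $\gamma=-2/(s+\alpha)$, so that $1+\gamma\langle w,\hat Gu\rangle=0$. The operator $Y=\operatorname{Re}(\gamma|u\rangle\langle w|)$ has at most one negative eigenvalue, and

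$$\det(1+Y)=\Big|1+\frac{\gamma\alpha}2\Big|^2-\frac{|\gamma|^2}4=\frac{|s|^2-1}{|s+\alpha|^2}>0 .$$

Thus $1+Y>0$, and $M+\gamma R|u\rangle\langle w|R$ is admissible. This is a contradiction. We conclude that $\|2\hat G-1\|\le1$, which is equivalent to (8). ∎

### C. Two consequences

Let $F(\zeta)$ be operator valued and holomorphic for $|\zeta|<r$, with $\operatorname{Re}F\ge0$. The Herglotz representation gives

$$\|F(\zeta)-F(0)\|\le\frac{2|\zeta|}{r-|\zeta|}\,\|\operatorname{Re}F(0)\|.\tag{9}$$

By (8), this applies to $G$ along any holomorphic family of admissible operators. It applies separately to each frequency or momentum block when the family conserves frequency or momentum.

For a Hermitian, translation-invariant Hamiltonian with admissible $M$ there is also the sum rule

$$\frac1\beta\sum_\omega\operatorname{tr}\operatorname{Re}G(k,i\omega)=\langle n_{k\downarrow}-n_{k\uparrow}\rangle\le1.\tag{10}$$

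Every matrix $\operatorname{Re}G(k,i\omega)$ is nonnegative, so (10) bounds the frequency sum of the right side of (9). This is why our estimates do not depend on $U$ or $\beta$.

## IV. SOLUTION OF THE MEAN-FIELD EQUATIONS

We prove Theorem 1 in the slightly more general form needed in Sec. VI. In (3) we replace $\epsilon a$ by $V(\epsilon)=\zeta\varphi(\epsilon)a$. Here $\varphi$ is real and odd, $|\varphi(\epsilon)|\le|\epsilon|$, and $|\zeta|\le2$. We allow any matrix $M_0$ such that

$$\operatorname{Re}\big(M_0+V(\epsilon)\big)\ge h/2\quad\text{for all real }\epsilon.\tag{11}$$

The tool is the theorem of Earle and Hamilton (1970). It concerns a holomorphic map of a bounded domain in a complex Banach space into itself, with image at positive distance from the complement. Such a map has a unique fixed point, to which all its orbits converge. Helton, Rashidi Far, and Speicher (2007) used it in a similar way for the Dyson equation of random matrix theory.

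### A. The impurity step

Let $M=M_0+\Delta$ be admissible. We first check that $G(i\omega)$ is invertible. Suppose $G(i\omega)u=0$ with $u\neq0$. The nonnegative pluriharmonic function $M\mapsto\operatorname{Re}\langle u,G(i\omega)u\rangle$ then vanishes at an interior point, and hence for all admissible $M$ that conserve frequency. By (8), $G(i\omega)u=0$ for all of them. This is impossible for the isolated atom $M=1$, where $G\sigma_3$ has a definite imaginary part by the Lehmann representation.

Inequality (8) now reads $\operatorname{Re}G^{-1}\ge\operatorname{Re}M$, that is,

$$\operatorname{Re}\Sigma(i\omega)\ge0 .$$

For the isolated atom, $\Sigma$ is bounded in $\omega$. Apply (9) to $\Sigma$ in a chain of discs along the segment from $1$ to $M$. This shows that $\sup_\omega\|\Sigma(i\omega)\|$ is bounded on every bounded set of $M$ with $\operatorname{Re}M\ge h/4$.

### B. The lattice step

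The new hybridization $\Delta'$ is defined by $B+\Sigma+\Delta'=(\int\rho\,G_\epsilon)^{-1}$. Let $X$ be multiplication by $B+\Sigma+V(\epsilon)$ on $L^2(\rho)\otimes\mathbb C^2$. Let $\Pi$ project onto constant functions, and put $\Pi_\perp=1-\Pi$.

Then $B+\Sigma+\Delta'$ is the Schur complement of $X$ on the constants. Since $V$ has mean zero,

$$\Delta'=-\Pi V\,(\Pi_\perp X\Pi_\perp)^{-1}\,V\Pi.\tag{12}$$

We have $\operatorname{Re}X\ge h/2+\operatorname{Re}\Sigma$ and $\|V\Pi\|\le2$, so $\|\Delta'\|\le8/h$.

The quadratic form of the Schur complement at a vector $u$ equals that of $X$ at $u+u_\perp$, for some $u_\perp$ of mean zero. Its real part is thus at least $\langle u,(h/2+\operatorname{Re}\Sigma)u\rangle$. Hence $\operatorname{Re}(M_0+\Delta')\ge h/2$.

The map $\Delta\mapsto\Delta'$ is bounded and holomorphic at each frequency, so it is holomorphic on $\ell^\infty$. It sends the domain

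$$\{\Delta:\ \|\Delta\|_\infty<9/h,\ \ \inf_\omega\operatorname{Re}(M_0+\Delta)>h/4\}$$

strictly into itself. This domain contains $\Delta=0$ and every admissible fixed point. The Earle-Hamilton theorem gives existence, uniqueness and convergence of the iteration.

Suppose that $\zeta$ is real or that $\varphi$ is bounded. Then $\sigma_3X$ is the sum of $-i\omega$, a self-adjoint operator and a bounded one. Using (12) and the bound on $\Sigma$, we obtain

$$\|G_\epsilon(i\omega)\|+\|\Delta(i\omega)\|\le K/|\omega|.\tag{13}$$

At $\zeta=1$ and fixed $M_0$, the constant does not depend on $\varphi$. This proves Theorem 1.

By (13), $B^{-1}\Delta$ is of trace class, and

$$Z_{\rm imp}=\det(1+e^{-\beta\sigma_3M_0})\,\det(1+B^{-1}\Delta)\,z(M_0+\Delta)\ne0 .$$

Its logarithm is defined by continuation from the isolated atom. The matrix logarithms in (5) are principal ones, as $G$ and $G_\epsilon$ have positive real parts.

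Finally, if $M_0$ depends holomorphically on $\zeta$, so do the iterates starting from $\Delta=0$. They are uniformly bounded, so the solution is holomorphic in $\zeta$.

## V. DERIVATION OF THE EXPANSION

Throughout this section, $j\ge m\ge j_0=\lceil C\ln(2/h)\rceil$ are integers. The constant in $j_0$ is taken so large that each factor $C(j/h)^C$ below is at most $e^{j/4}$ for all $j\ge j_0$.

When $\mathcal O_d=f_d$, we subtract the free energy of the isolated atom. The hopping term has norm at most 1 per site, so $|\mathcal O_d|\le1$ in both cases.

### A. Truncation of the band

The bandwidth grows as $\sqrt d$. A hopping amplitude with a fixed imaginary part would therefore violate admissibility at large $d$. To avoid this we first remove the tails of the density of states.

Let $A_m$ be the sum of the terms of degree less than $m$ in the Taylor series of $\arcsin$. Define

$$\varphi(\epsilon)=r\,A_m\big(\sin(\epsilon/r)\big),\qquad r=e\sqrt m .$$

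This is an odd trigonometric polynomial with frequencies at most $\sqrt m$. The Taylor coefficients of $\arcsin$ are nonnegative and sum to $\pi/2$. Treating $|\epsilon|\le\pi r/2$ and $|\epsilon|>\pi r/2$ separately, we find

$$|\varphi(\epsilon)|\le\min(|\epsilon|,5\sqrt m),\qquad|\varphi(\epsilon)-\epsilon|\le2r\,|\epsilon/r|^m.$$

The moment bound (A2) then gives, for $L>2m$,

$$\delta_m:=|\Lambda|^{-1}\sum_k|\varphi(\epsilon_k)-\epsilon_k|\le2r\,e^{-m}.$$

Replacing $T$ by $\varphi(T)$ changes $H$ by at most $\delta_m|\Lambda|$ in norm. It therefore changes the free energy per site by at most $\delta_m$.

For the Green's function, consider

$$M(s,u)=M_0+\big[T+s(\varphi(T)-T)\big]a+u\,w,\qquad0\le s\le1.$$

Here $w$ acts on each site as multiplication by a matrix $w(i\omega)$ of norm at most 1, which is nonzero for finitely many $\omega$. The operator $M(s,u)$ is admissible for $|u|<h$.

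We evaluate $\partial_s\partial_u\ln Z$ at $u=0$ in both orders:

$$\partial_s\sum_\omega\operatorname{tr}\big[w\,G^{\rm loc}\big]=\frac1{|\Lambda|}\sum_{k,\omega}\big(\varphi(\epsilon_k)-\epsilon_k\big)\operatorname{tr}\big[a\,\partial_uG(k,i\omega)\big].$$

Equations (9) and (10) justify differentiating under the frequency sum. They also give $\|\partial_uG\|\le(2/h)\operatorname{tr}\operatorname{Re}G$, so the right side is at most $4\beta\delta_m/h$ in modulus.

Now take $w(i\omega)$ to be $e^{-i\omega\tau}$ times a matrix unit, on a growing symmetric set of frequencies. Each element of $G^{\rm loc}(\tau)$ is seen to change by at most $4\delta_m/h$. For both observables,

$$\text{the truncation changes }\mathcal O_d\text{ by at most }e^{-m/2}.\tag{14}$$

### B. A convergent expansion around the atomic limit

We connect the truncated model to isolated atoms through the family

$$M(\zeta)=M_0+\lambda(1-\zeta^2)+\zeta\,\varphi(T)\,a,\qquad\lambda=25m/h.\tag{15}$$

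The added field vanishes at $\zeta=1$, as in the linear $\delta$ expansion (Duncan and Jones, 1993). We write $\mathcal O_{d,m}(\zeta)$ for the observable in this model.

Put $\eta=h/(8\lambda)=h^2/(200m)$. For $|\zeta|\le1+\eta$ and $y=\operatorname{Im}\zeta$, we have $\operatorname{Re}(1-\zeta^2)\ge2y^2-3\eta$. Therefore

$$\operatorname{Re}M(\zeta)\ge h-3\eta\lambda+2\lambda y^2-5\sqrt m\,|y|\ge h-\frac{3h}8-\frac h8=\frac h2.\tag{16}$$

By Lemma 1, $\mathcal O_{d,m}(\zeta)$ is holomorphic in this disc, which contains the physical point $\zeta=1$.

Apply (9) to each block $G(k,i\omega)$, and use (10) at $\zeta=0$. For $|\zeta|\le1+\eta/2$ this gives $\|G(k,\tau)\|\le7/\eta$ for all $\tau$, including $\tau=0^-$. The free energy obeys

$$\partial_\zeta f=-|\Lambda|^{-1}\sum_k\operatorname{tr}\big[\partial_\zeta M\;G(k,0^-)\big].$$

In both cases we obtain, uniformly in $d$ and $L$,

$$|\mathcal O_{d,m}(\zeta)-\mathcal O_{d,m}(0)|\le C(m/h)^3,\qquad|\zeta|\le1+\eta/2 .$$

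We stop the Taylor series in $\zeta$ at order

$$n=\lceil800\,j^2/h^2\rceil .$$

By Cauchy's estimate, the error for $|\zeta|\le1$ is at most

$$C(m/h)^3\,\eta^{-1}e^{-n\eta/4}\le\tfrac12e^{-j/2}.\tag{17}$$

### C. Approximation by polynomials in 1/d

Call a connected multigraph *even* if all its degrees are even. For an even graph $\Gamma$ with a root vertex, define

$$I_\Gamma[\varphi]=\sum_x\ \prod_{\{u,v\}\in\Gamma}\varphi(T)_{x_ux_v}.$$

The sum runs over all placements of the vertices on the lattice with the root at the origin.

**Lemma 2.** *The Taylor polynomial of order $n$ of $\mathcal O_{d,m}(\zeta)$ equals $\sum_\Gamma w_\Gamma(\zeta)I_\Gamma[\varphi]$, summed over even graphs with at most $n$ lines. The polynomials $w_\Gamma$ do not depend on $d$ or $L$. For $|\zeta|\le1$, the weights of the graphs with at least one line satisfy $\sum_\Gamma|w_\Gamma|\le(n/h)^{Cn}$.*

*Proof.* Since $\varphi$ is odd and the lattice is bipartite, $\varphi(T)_{xx}=0$. Replace the amplitudes $\zeta\varphi(T)_{xy}$ by independent variables $t_{xy}=t_{yx}$. Expand $\beta^{-1}\ln Z$, or $G_{00}(\tau)$, in these variables and in the remaining $\zeta$.

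A monomial in the $t_{xy}$ defines a multigraph on distinct sites. Its coefficient can be computed with all other amplitudes set to zero, so it depends only on the abstract graph. It vanishes unless the graph is connected and, in the case of $G_{00}$, contains the origin. The symmetry $c_x\to-c_x$ forces all degrees to be even.

Such a graph with at most $n$ lines has at most $n$ vertices. On these vertices take $|\zeta|\le1$ and $|t_{xy}|\le h/(4n)$, and rescale $(\zeta,t)$ to $(u\zeta,ut)$. For $|u|<1+\eta$, the real part of $M$ is at least $h-3h/8-h/2>0$.

The argument of Sec. V.B, applied in the variable $u$, shows that $\beta^{-1}\ln Z$ and $G_{00}(\tau)$ vary by at most $Cn(m/h)^3$ on this polydisc. Each nonconstant coefficient is thus bounded by $Cn(m/h)^3(4n/h)^n$. There are at most $(n^2+1)^n$ graphs and $n+1$ powers of $\zeta$.

It remains to remove the restriction to distinct sites. We do this by Möbius inversion on the partitions of the vertex set. Identifying vertices leaves a graph even, and the Möbius coefficients have absolute sum at most $n!$. ∎

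In momentum space, $I_\Gamma[\varphi]$ is the average of $\prod_l\varphi(\epsilon_{k_l})$ over the line momenta $k_l$, subject to conservation at each vertex. It therefore converges as $L\to\infty$. The bounds (17) and (14) are uniform in large $L$, so the thermodynamic limits of $\mathcal O_{d,m}(\zeta)$ and $\mathcal O_d$ exist. From now on $L=\infty$.

Let $\varphi_q$ be the Taylor polynomial of $\varphi$ of degree less than $q=\lceil e^4jn\rceil$. Bernstein's inequality gives $|\varphi^{(q)}|\le5\sqrt m\,m^{q/2}$. Together with (A2), this yields

$$\|\varphi-\varphi_q\|_{L^n(\rho_d)}\le5\sqrt m\,\frac{(mqn)^{q/2}}{q!}\le5\sqrt m\,e^{-q}.$$

Every line of an even graph lies on a cycle, so each $k_l$ is uniformly distributed over the Brillouin zone. Replacing one line at a time and using Hölder's inequality, we find

$$|I_\Gamma[\varphi]-I_\Gamma[\varphi_q]|\le n\,(10\sqrt m)^n\,e^{-q}.$$

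The total weight in Lemma 2 is at most $e^{jn}$. Replacing $\varphi$ by $\varphi_q$ in all graphs therefore costs less than $\frac12e^{-j/2}$.

We claim that $I_\Gamma[\varphi_q]$ is a polynomial in $1/d$ of degree at most $nq/2$. Assign a power of $T$ to each line, with total degree $s\le nq$. The resulting term is $(2d)^{-s/2}$ times a number of lattice walk configurations with $s$ unit steps.

An Euler tour of $\Gamma$ joins these walks into one closed walk. Each coordinate direction is thus used an even number of times. Hence $s$ is even and at most $s/2$ directions occur. The number of configurations is $\sum_{l\le s/2}\binom dlN_l$, with $N_l$ independent of $d$. This holds for every $d\ge1$ and proves the claim.

Combining this with (17), we have polynomials $P_{m,j}$ in $1/d$ and $\zeta$ such that, for all $d\ge1$ and $|\zeta|\le1$,

$$|\mathcal O_{d,m}(\zeta)-P_{m,j}(1/d,\zeta)|\le e^{-j/2},\qquad\deg_{1/d}P_{m,j}\le Q_j:=\lceil Cj^5/h^4\rceil.\tag{18}$$

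### D. From polynomials to asymptotic series

The following inequality is proved in Appendix B.

**Lemma 3.** *Let $P(x)=\sum_{i\le Q}P^{(i)}x^i$, with $Q\ge1$, satisfy $|P(1/d)|\le1$ for all integers $d\ge1$. Then, for all $d,p\ge1$,*

$$|P^{(i)}|\le2(4Q^4)^i,\qquad\Big|P(1/d)-\sum_{i<p}P^{(i)}d^{-i}\Big|\le3\,(4Q^4/d)^p .$$

Put $P_j=P_{j,j}(\cdot,1)$. By (14) and (18), $|\mathcal O_d-P_j(1/d)|\le2e^{-j/2}$. Hence

$$\mathcal O_d=P_{j_0}(1/d)+\sum_{j\ge j_0}(P_{j+1}-P_j)(1/d).$$

For every $d$, the first term is bounded by 3 and the $j$th difference by $4e^{-j/2}$.

We apply Lemma 3 to each term. The coefficients $\mathcal O^{(i)}=\lim_jP_j^{(i)}$ exist, and the remainder after $p$ terms is at most

$$\Big(\frac C{h^{16}d}\Big)^p\Big[j_0^{20p}+\sum_{j\ge j_0}e^{-j/2}(j+1)^{20p}\Big].$$

The sum is bounded by $(Cp)^{20p}$. This is (4).

As $\beta\to\infty$, $f_d$ tends to the ground-state energy per site. By (4), each coefficient is bounded uniformly in $\beta$, and every limit point of the coefficients satisfies (4) for the ground-state energy. The coefficients of an asymptotic series are unique, so the limits exist. This completes the proof of Theorem 2.

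The same telescoping applies at fixed $m$ to the sequence $P_{m,j}$, $j\ge m$. It has two consequences that we use below.

(a) The function $\mathcal O_{d,m}(\zeta)$ has a $1/d$ expansion that is uniform for $|\zeta|\le1$. Its coefficients $\mathcal O_m^{(i)}(\zeta)$ are holomorphic in the open disc and continuous on its closure. By Cauchy's formula, they may be computed order by order in $\zeta$.

(b) As $m\to\infty$, $\mathcal O_m^{(i)}(1)\to\mathcal O^{(i)}$. Indeed, both numbers differ from $P_m^{(i)}$ by at most $K\sum_{j\ge m}e^{-j/2}j^{20i}$.

## VI. THE FIRST TWO COEFFICIENTS

### A. Expansion around the impurity model

Fix $m$. By (16), the family (15) satisfies (11), with $M_0$ replaced by $M_0+\lambda(1-\zeta^2)$. Section IV therefore provides a mean-field solution $\Delta$ that is holomorphic for $|\zeta|<1+\eta$ and vanishes at $\zeta=0$.

Put $J(\epsilon)=\zeta\varphi(\epsilon)a-\Delta$. Adding and subtracting the bath on each site gives

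$$Z=Z_{\rm imp}^{|\Lambda|}\,\big\langle e^{-\bar cJ(T)c}\big\rangle ,$$

where the average is over independent impurities.

We expand in impurity cumulants, following Metzner (1991) and Rubtsov *et al.* (2008). The logarithm of the average is a sum of connected graphs with cumulants as vertices and lines $-J$. The sums over sites are unrestricted. Since $J=O(\zeta)$, finitely many graphs occur at each order in $\zeta$. We use the expansion only order by order, which is enough by (a).

The two-leg cumulant is $G$. Chains of such vertices turn each line into

$$D(\epsilon)=-J(1+GJ)^{-1}=-J+JG_\epsilon J=G^{-1}(G_\epsilon-G)G^{-1}.\tag{19}$$

Closed rings of them give $\int\rho_d\,\ell$, where

$$\ell(\epsilon)=\frac12\sum_\omega\operatorname{tr}\big[2\ln G-\ln G_\epsilon-\ln G_{-\epsilon}\big].$$

The summand is bounded by $K(1+\epsilon^2)/\omega^2$. To check this, compare each logarithm with $\ln(B+\Sigma)$ and use (13); the terms linear in $\varphi$ cancel. We arrive at

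$$-\beta f_{d,m}=\ln Z_{\rm imp}+\int\rho_d\,\ell+\{\text{even graphs with lines }D\text{ and all degrees}\ge4\}.\tag{20}$$

Similarly, the lattice Green's function is

$$G_{\epsilon_k}+(1+GJ)^{-1}\,\Theta(k)\,(1+JG)^{-1},\tag{21}$$

where $\Theta$ is the sum of connected graphs of the same kind with two external legs.

By (19), the self-consistency condition is exactly $\int\rho\,D=0$. At each order in $\zeta$, $D$ is therefore a finite sum of time kernels multiplied by the functions $\varphi^l-\int\rho\,\varphi^l$. These are trigonometric polynomials with Gaussian mean zero. We call a line carrying such a function *centered*.

The time integrals do not depend on $d$. They converge because the cumulants are bounded and, by (13), each time kernel is square integrable or a delta function. The delta function occurs only with the factor $\varphi$. It does not contribute to a line from a vertex to itself, since $\varphi(T)_{xx}=0$.

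### B. Power counting

It remains to estimate the sums over sites. Consider one placement of an even graph. Let $n_0$ be the number of centered lines whose two ends lie at the same site. Let $s_i$ be the total length of all lines along direction $i$. An Euler tour shows that $s_i$ is even. Define the *excess* of the placement by

$$\nu=n_0+\sum_{i:\,s_i>0}\Big(\frac{s_i}2-1\Big).$$

**Lemma 4.** *For $p=1,2$, the placements with $\nu\ge p$ contribute $O(d^{-p})$ in total.*

*Proof.* By (A3) and (A4), a placement contributes at most $Kd^{-n_0}\prod_i(K/\sqrt d)^{s_i}$. If $\nu\ge p$, this is at most

$$Kd^{-p}\prod_{i:\,s_i>0}(K/\sqrt d)^{s_i}\,d^{\min(s_i/2-1,\,2)}.$$

The sum of this product over all placements factorizes over the $d$ coordinates. In one coordinate, the number of choices with a given $s_i$ grows polynomially in $s_i$. Each factor is therefore $1+O(1/d)$, and the product of the $d$ factors is bounded. ∎

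**Lemma 5.** *Let $X$ be a set of vertices of degree at least 4 in an even graph. Suppose that exactly two lines leave $X$ and that all lines inside $X$ are centered. Then in every placement, either some line inside $X$ has length zero, or the lines inside $X$ have total length at least 3 along some direction.*

*Proof.* Choose a minimal nonempty $S\subset X$ that is left by exactly two lines. The degree condition implies that $S$ contains a line. If all vertices of $S$ lie at one site, that line has length zero.

Otherwise a hyperplane normal to some coordinate axis divides $S$ into two nonempty parts. Cuts in an even graph are even, so by minimality at least four lines leave each part. At least $(4+4-2)/2=3$ lines join the two parts. ∎

We first treat the Green's function. Integrating the second term of (21) over $k$ closes each graph with one line that need not be centered. Place a two-leg vertex on that line, and apply Lemma 5 to the set of all other vertices. Since $s_i$ is even, $\nu\ge1$ for every placement, and the graph is $O(1/d)$. The first term of (21) gives $\int\rho_d\,G_\epsilon=G+O(1/d)$. The leading coefficient of the local Green's function is thus $G$.

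The graphs in (20) fall into two classes.

*Graphs with a cut of two lines.* Apply Lemma 5 to both sides of the cut. If it yields the same direction on both sides, that direction has $s_i\ge6$. Otherwise each side adds at least 1 to the excess. In either case $\nu\ge2$.

*Graphs without such a cut.* Here every direction that is used has $s_i\ge4$. If no direction is used, then $n_0\ge2$, because there are at least two lines. So $\nu\le1$ requires $n_0=0$ and a single direction with $s_i=4$. There are then at most four lines and at least two vertices. The graph must consist of two vertices on neighboring sites, joined by four lines.

We now evaluate this last graph. By lattice symmetry, nearest neighbors $x,y$ have

$$D(T)_{xy}=\frac1{\sqrt{2d}}\int\rho_d\,\epsilon D=\frac{D_1+O(1/d)}{\sqrt{2d}},\qquad D_1=\int\rho\,\epsilon D .$$

On one bond, the graph is the part of

$$\frac1{4!}\binom42\big\langle(\bar c_xD_{xy}c_y)^2(\bar c_yD_{yx}c_x)^2\big\rangle$$

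in which the four fields on each site form one cumulant. It equals $\frac14\operatorname{Tr}[\kappa(D_{xy}\otimes D_{xy})]^2$. There are $d$ bonds per site.

Expanding the ring term by (A4), we obtain, order by order in $\zeta$,

$$-\beta f_m^{(0)}=\ln Z_{\rm imp}+\int\rho\,\ell,\tag{22}$$

$$-\beta f_m^{(1)}=-\frac1{16}\int\rho\,(\epsilon^4-6\epsilon^2+3)\,\ell+\frac1{16}\operatorname{Tr}\big[\kappa(D_1\otimes D_1)\big]^2.\tag{23}$$

The right sides, and $G(\tau)$, are holomorphic for $|\zeta|<1+\eta$. By (a), these identities and the identification of the Green's function hold at $\zeta=1$.

### C. Removal of the truncation

Let $\Delta_m$ be the solution at $\zeta=1$. By (13), $\|\Delta_m(i\omega)\|\le K/|\omega|$ uniformly in $m$, so the sequence is relatively compact in $\ell^2$. As $m\to\infty$, $\varphi(\epsilon)\to\epsilon$, while $\|G_\epsilon\|\le2/h$. By dominated convergence, every limit point solves (3). Uniqueness shows that $\Delta_m$ converges to the solution of Theorem 1.

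The impurity quantities $G$, $\kappa$ and $Z_{\rm imp}$ converge by their continuity in $\Delta$. The integrals of $\ell$ converge by the bound $K(1+\epsilon^2)/\omega^2$ on its summand. The second form in (19) shows that $D_1$ converges uniformly in $\omega$. By (b), Eqs. (22) and (23) hold for the untruncated model, and so does the statement about $G$.

Equation (22) is (5). In (23) we integrate by parts four times and use

$$\partial_\epsilon^4\operatorname{tr}\ln G_\epsilon=6\operatorname{tr}(aG_\epsilon)^4 .$$

Moreover, (3) gives $a\int\rho\,\epsilon G_\epsilon=1-(B+\Sigma)G=\Delta G$. Since $a^{-1}=-a$, it follows that $D_1=-G^{-1}a\Delta=-\tilde t$. This yields (6) and completes the proof of Theorem 3.

As an example, take $U=0$ and $b=h\sigma_3$. Then $\kappa=0$, and $\ell(\epsilon)=\sum_\omega\ln[1+\epsilon^2/(\omega^2+h^2)]$ up to a constant. Each logarithm is a positive superposition of the functions $1-e^{-s\epsilon^2}$ with $s>0$. Also,

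$$\int\rho\,(\epsilon^4-6\epsilon^2+3)\,e^{-s\epsilon^2}=\frac{12s^2}{(1+2s)^{5/2}}>0 .$$

Equation (23) then gives $f^{(1)}<0$, as stated in Sec. II.C.

## VII. CONCLUSION

For the attractive and half-filled repulsive Hubbard models in any nonzero symmetry-breaking field, the exactness of DMFT at $d=\infty$ is the first of a hierarchy of estimates. The error is of order $1/d$. For the free energy, the first correction is computable from the impurity model alone. Every further order is controlled, uniformly in the interaction and down to zero temperature.

The method has three limitations.

1. The expansion to all orders requires $h>0$. In zero field we have proved only the power-law bound of the Corollary.
2. The repulsive model is covered only when the staggered field exceeds the absolute value of the chemical potential. The doped paramagnetic metal is not included.
3. The exponents in (4) are crude, and the bound is not numerically useful at $d=3$. We also make no claim that the series converges.

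The first two limitations come from the need for a zero-free disc in Sec. V.B. Within the argument given here, that disc may shrink toward the physical point as a power of the truncated bandwidth. Finding such a disc for other models is the natural route to extending the result.

## APPENDIX A: FUNCTIONS OF THE HOPPING MATRIX

On $\mathbb Z^d$, the exponential of $T$ factorizes into Bessel functions:

$$(e^{iuT})_{0x}=\prod_{l=1}^di^{\,x_l}J_{x_l}\big(u\sqrt{2/d}\big).\tag{A1}$$

In particular, $\int\rho_d\,e^{u\epsilon}=I_0(u\sqrt{2/d})^d$. The Taylor coefficients of $I_0(y)$ are bounded by those of $e^{y^2/4}$, so the even moments of $\rho_d$ are bounded by the Gaussian ones. Since $(2p-1)!!\le p^p$, we have for integers $p\ge1$

$$\|\epsilon\|_{L^p(\rho_d)}\le\|\epsilon\|_{L^{2p}(\rho_d)}\le\sqrt p.\tag{A2}$$

The same bound holds on the torus when $L>2p$, because no walk of $2p$ steps winds around it.

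Let $\psi$ be a fixed trigonometric polynomial. From (A1) and $|J_n(y)|\le|y/2|^{|n|}$,

$$|\psi(T)_{0x}|\le K\,(K/\sqrt d)^{|x|_1}.\tag{A3}$$

Finally, $J_0(u\sqrt{2/d})^d=e^{-u^2/2}\,[1-u^4/(16d)+O(d^{-2})]$. This gives

$$\psi(T)_{00}=\int\rho_d\,\psi=\int\rho\,\psi-\frac1{16d}\int\rho\,(\epsilon^4-6\epsilon^2+3)\,\psi+O(d^{-2}).\tag{A4}$$

## APPENDIX B: POLYNOMIALS BOUNDED AT THE POINTS 1/d

We prove Lemma 3 by the argument of Chen *et al.* (2024). Markov's inequality states that a polynomial of degree at most $Q$ satisfies $\|P'\|\le2Q^2\|P\|/|I|$ in the supremum norm on an interval $I$. For $I=[0,1/(2Q^2)]$ it reads $\|P'\|\le4Q^4\|P\|$.

Every point of $I$ lies within $1/(8Q^4)$ of a point $1/d\in I$. Hence $\|P\|\le1+\frac12\|P\|$, so $\|P\|\le2$. Iterating Markov's inequality bounds the $i$th derivative on $I$ by $2(4Q^4)^i$. This gives the bound on the coefficients. By Taylor's theorem it also gives the remainder bound for $d\ge2Q^2$.

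For $d<2Q^2$, put $y=4Q^4/d\ge2$. The remainder is then at most $1+2\sum_{i<p}y^i\le3y^p$. ∎
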